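\documentclass[reqno,10pt]{article}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\T}{\mathbb T}
\newcommand{\Leb}{\mathscr L^1}
\newcommand{\Mc}{\mathscr M^{\rm c}(\T)}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cV}{\mathcal V}
\newcommand{\mass}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\partial}
\renewcommand{\d}{\,\mathrm d}
\newcommand{\rme}{\mathrm e}

\begin{document}

\title{\bf Condensation in fourth order degenerate diffusion equations\\ and singularities of crystal surfaces}
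\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider periodic solutions of $\de_tu+u^n\de_x^4u=0$, $n\ge1$, with smooth positive data. For $n=1$ this is the exponential crystal surface model $\de_th=\Delta\rme^{-\Delta h}$, and for $n=4/3$ it is the equation of a step train in the attachment-detachment-limited regime. The existence theory for both models allows the conserved density to be a measure with a singular part. It leaves open whether smooth data can produce such a part, or can lose smoothness at all.

We prove that both things happen, and that the critical exponent for condensation is $3/2$. If $1\le n<3/2$, there is an open set of smooth data for which $u$ reaches zero in finite time and Dirac masses are present on a set of times of positive measure. These masses are corners of the surface in the first model and facets in the second. If $n\ge3/2$, every solution is smooth and positive outside a compact null set of times.

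For the exponential model in dimensions $1$, $2$ and $3$, every smooth datum whose Dirichlet energy exceeds a universal constant blows up in finite time.
\end{abstract}

\noindent{\em Keywords}: fourth order degenerate diffusion, crystal surface relaxation, finite time blow-up, condensation, measure valued solutions, critical exponent.

\section{Introduction}

This paper is concerned with the loss of positivity in the periodic problem
\begin{equation}\label{eq:u}
\de_tu+u^n\de_x^4u=0\quad\text{in }(0,+\infty)\times\T,\qquad u(0,\cdot)=u_0\quad\text{in }\T:=\mathbb R/\mathbb Z,
\tag{1.MLE}
\end{equation}
under the standing assumptions
\begin{equation}\label{hp}
n\ge1,\qquad u_0\in C^\infty(\T),\qquad \min u_0>0.
\tag{1.$u_0$}
\end{equation}
The equation is a conservation law for the density $v=H(u)$, where
\begin{equation}\label{def:H}
H(r):=-\log r\quad\text{if }n=1,\qquad H(r):=\frac{r^{1-n}}{n-1}\quad\text{if }n>1,\qquad H(0):=+\infty.
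\tag{1.$H$}
\end{equation}
Indeed $H'(r)=-r^{-n}$, so that
\begin{equation}\label{eq:v}
\de_tv+\de_x^4\beta(v)=0,\qquad \beta:=-H^{-1}.
\end{equation}
The function $\beta$ is increasing and bounded from above. Diffusion therefore saturates at large densities, and a zero of $u$ is a point at which $v$ might concentrate a positive amount of mass. We ask whether this really occurs.

\paragraph{Crystal surfaces and the modified lubrication equation.}
The question has come up in three settings. The first is the equation
\begin{equation}\label{eq:exp}
\de_th=\Delta\,\rme^{-\Delta h}\qquad\text{in }(0,+\infty)\times\T^d
\tag{1.EXP}
\end{equation}
for the height of a relaxing crystal, obtained from solid-on-solid dynamics by \textsc{Krug-Dobbs-Majaniemi} \cite{KDM} and \textsc{Marzuola-Weare} \cite{MW}. The function $u=\rme^{-\Delta h}$ solves $\de_tu+u\Delta^2u=0$. Global regular solutions are known under smallness conditions on the data \cite{GM,LS,Amb}; see also \cite{PX}. For large data, \textsc{Liu-Xu} \cite{LX} and \textsc{Gao-Liu-Lu} \cite{GLL19} constructed global solutions in which $\Delta h$ is a measure and only its absolutely continuous part enters the exponential. The possible singular part is called a \emph{latent singularity} in \cite{GLL19}. Simulations suggest that the valleys of a smooth profile sharpen \cite{MW}, but these results do not decide whether a smooth solution can break down.

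The second is the equation
\begin{equation}\label{eq:adl}
\de_ts=-s^2\,\de_x^4(s^3)
\end{equation}
for the slope $s$ of a monotone step train in the attachment-detachment-limited regime; here the variable $x$ is the height. It was studied by \textsc{Al Hajj Shehadeh-Kohn-Weare} \cite{AKW}; see also the survey of open questions \cite{Kohn}. Up to a factor $3$ in time, $u=s^3$ solves \eqref{eq:u} with $n=4/3$. Periodic weak solutions are positive almost everywhere \cite{GLL17}, and a singular part of $1/s$ is again allowed in \cite{GLLX}. Strict positivity is known when a logarithmic term is added to the energy \cite{GJLW}, and was left open for \eqref{eq:adl} itself.

Finally, \eqref{eq:u} is the \emph{modified lubrication equation} of \textsc{Bertozzi} \cite{Ber}. Entropy bounds exclude finite time singularities for large $n$; the argument, recalled in \S\ref{sec:ex}, works for $n\ge5/3$. The formal expansions and computations of \cite{Ber}, which use boundary conditions to force a singularity when $n$ is large, show a transition from finite time to infinite time touchdown at $n=3/2$. We know of no earlier proof that an unforced solution loses positivity for some $n\ge1$.

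\paragraph{Measures with continuous densities and a defect of energy.}
Our starting point is the work of \textsc{Fornaro-Lisini-Savar\'e-Toscani} \cite{FLST} on second order drift-diffusion equations with a bounded nonlinearity $\beta$. They observed that the distributional formulation does not determine a measure valued solution. Their remedy is to require that the density be continuous as a function with values in $[0,+\infty]$, and that the singular part live where this density is infinite. A bound on the dissipation makes this structure stable under approximation. In their setting it leads to uniqueness, and the singular part can only decrease.

We carry this class of measures over to \eqref{eq:v}. It still gives uniqueness, and it now serves to show that a singular part must be \emph{created}. The proof has two steps.

First, since the singular part is tied to the zeros of the continuous function $u$, we can compute its effect on the surface energy $\frac12\int|\de_xh|^2$. We show that $\de_x^2u$ is bounded for almost every time. If $n\ge3/2$ this is incompatible with a zero of $u$. If $n<3/2$ it leads to the classical energy identity, as long as the solution has no atoms.

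Second, we show that the dissipation in the classical identity is too small to let the surface flatten as fast as it does. The mechanism is easiest to see for \eqref{eq:exp}. There the dissipation is at most $3\|\de_th\|_{L^2}$, so the loss of energy is controlled by the length of the trajectory. The energy is quadratic in the amplitude of the datum, while one expects the length to be linear.

We also borrow the regularization of the mobility from \cite{BF}, the weighted integrations by parts of thin film theory \cite{BBD,BP}, and the square root inequality of \cite{LV}. The convex structure in the height variable was already used in \cite{AKW,GLLX,GLL19}.

\paragraph{Plan of the paper.}
Section \ref{sec:main} contains the notion of solution (\S\ref{sec:def}), the well-posedness theorem (\S\ref{sec:wp}), the results on the critical exponent (\S\ref{sec:crit}) and the blow-up theorem for \eqref{eq:exp} (\S\ref{sec:multi}). Section \ref{sec:tools} collects the estimates that hold at a fixed time; the main one is Theorem \ref{thm:static}. The results of Section \ref{sec:main} are proved in Section \ref{sec:proofs}.

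\section{Definitions and main results}\label{sec:main}

A subscript $t$ denotes the value at time $t$, and a prime denotes $\de_x$. We write $\|\cdot\|_p$ for the $L^p$ norm. Integrals without a domain are over the whole torus, which has unit volume.

\subsection{Measure valued solutions to \eqref{eq:u}}\label{sec:def}

\paragraph{Positive solutions.}
We use two standard facts \cite{Eid,Lun} about the equation $\de_tu+a(u)\Delta^2u=0$ on $\T^d$, where $a:(0,+\infty)\to(0,+\infty)$ is smooth.
\begin{itemize}
\item[(P1)] A smooth positive datum generates a unique smooth positive solution on a maximal interval $[0,T_*)$. We call it the classical solution.
\item[(P2)] (Schauder estimates.) Suppose that on a cylinder $(t_0,t_1)\times B$ a smooth solution is bounded away from $0$ and bounded in a H\"older norm in $(t,x)$. Then all its derivatives are bounded on $(t_0',t_1)\times B'$ for $t_0'>t_0$ and $B'\Subset B$. The bounds depend only on these data and on bounds for $a$, $1/a$ and their derivatives on the range of $u$.
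\end{itemize}
The mass $\mass:=\int H(u_0)\d x$ is conserved by classical solutions of \eqref{eq:u}. Using the symmetry $u\mapsto\lambda u(\lambda^nt,x)$, we always normalize it as follows:
\begin{equation}\label{eq:norm}
\mass=0\quad\text{if }n=1,\qquad \mass=1\quad\text{if }n>1.
\end{equation}
We denote by $\bar u:=H^{-1}(\mass)$ the corresponding constant state.

\paragraph{Solutions with a singular part.}
The next definition adapts \cite[Definition 2.1]{FLST}.

\begin{definition}[Measures with continuous densities]\label{def:Mc}
A finite signed measure $\mu$ on $\T$ belongs to $\Mc$ if there is a continuous $u:\T\to[0,+\infty)$ with $H(u)\in L^1(\T)$ such that
\begin{equation}\label{eq:Mc}
\mu=H(u)\Leb+\mu^\perp,\qquad \mu^\perp\ge0,\qquad \mu^\perp(\{u>0\})=0.
\end{equation}
The \emph{height} of $\mu$ is the Lipschitz function $h$ with zero mean such that $h''=\mu-\mu(\T)\Leb$.
\end{definition}

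The set $\{u=0\}$ is closed and Lebesgue negligible. Hence \eqref{eq:Mc} is the Lebesgue decomposition of $\mu$, and $u$ is determined by $\mu$.

\begin{definition}[Measure valued solutions]\label{def:sol}
A weakly$^*$ continuous family $\mu_t=H(u_t)\Leb+\mu_t^\perp\in\Mc$, $t\ge0$, is a measure valued solution of \eqref{eq:u} if $\mu_0=H(u_0)\Leb$, the function $u$ is continuous in $(t,x)$, $\sup_t\|u_t\|_{H^2}<+\infty$, and
\begin{equation}\label{eq:weak}
\de_t\mu=\de_x^4u\qquad\text{in the sense of distributions.}
\end{equation}
\end{definition}

For such a solution $\mu_t(\T)=\mass$, and $|\mu_t|(\T)$ is bounded because $H(u)$ is bounded from below. The height is a Lipschitz curve in $L^2(\T)$, and
\begin{equation}\label{eq:ht}
\de_th=u''.
\end{equation}
When $n=1$, this is \eqref{eq:exp} with the singular part of $h''$ left out of the exponential.

\begin{remark}[The role of the last condition in \eqref{eq:Mc}]
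Let $n=1$ and $\alpha>0$. The measure $\mu=\alpha(\delta_0-\Leb)$, with $u\equiv\rme^\alpha$, is a stationary solution of \eqref{eq:weak}. It does not belong to $\Mc$, since its atom lies at a point where $u>0$. Singular solutions of this kind exist for trivial reasons and say nothing about the evolution of smooth data.
\end{remark}

\paragraph{Surface energy and dissipation functionals.}
We set
\begin{equation}\label{eq:func}
\cE(\mu):=\frac12\int|h'|^2\d x,\qquad
\cI(u):=\int_{\{u>0\}}\frac{|u'|^2}{u^n}\d x,\qquad
\cD(u):=\int_{\{u>0\}}u^n|u''''|^2\d x.
\end{equation}
Along classical solutions $\cD$ is the dissipation of $\frac12\|u''\|_2^2$, and the Fisher functional $\cI$ is the dissipation of $\cE$:
\begin{equation}\label{eq:EI}
\cE(\mu_t)+\int_0^t\cI(u_s)\d s=\cE(\mu_0).
\end{equation}
If $n>1$, then $\mu$ is a probability measure. We measure its spread by
\begin{equation}\label{eq:V}
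\cV(\mu):=\iint \mathsf d(x,y)\big(1-\mathsf d(x,y)\big)\d\mu(x)\d\mu(y),
\end{equation}
where $\mathsf d$ is the distance on $\T$. This functional is weakly continuous and vanishes exactly on Dirac masses.

\subsection{Existence, stability, and approximation}\label{sec:wp}

For $0\le\eps\le1$ let
\begin{equation}\label{eq:reg0}
H_\eps(r):=H(r)+\frac\eps r,\qquad a_\eps(r):=-\frac1{H_\eps'(r)}=\frac1{r^{-n}+\eps r^{-2}},
\end{equation}
and let $u^\eps$ be the classical solution of
\begin{equation}\label{eq:reg}
\de_tu^\eps+a_\eps(u^\eps)\,\de_x^4u^\eps=0,\qquad u^\eps(0,\cdot)=u_0.
\end{equation}

\begin{theorem}[Existence, uniqueness, and approximation]\label{thm:wp}
Problem \eqref{eq:u} has a unique measure valued solution, and it has the following properties.
\begin{enumerate}
\item It agrees with the classical solution on $[0,T_*)$. If $T_*<+\infty$, then $\min u_t\to0$ as $t\uparrow T_*$.
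\item For $\eps>0$ the solution $u^\eps$ is global, and $u^\eps\to u$ locally uniformly as $\eps\downarrow0$.
\item The function $u$ is smooth on $\{u>0\}$ and, for a constant $C=C(n,u_0)$,
\begin{equation}\label{eq:diss}
\int_0^{+\infty}\big(\cD(u_t)+\cI(u_t)\big)\d t\le C,\qquad \|u_t-\bar u\|_\infty\le Ct^{-1/2}.
\end{equation}
\end{enumerate}
The heights of two solutions satisfy $\|h_t-\tilde h_t\|_2\le\|h_0-\tilde h_0\|_2$.
\end{theorem}

In particular every solution is smooth and positive for large times, so any singularity is transient.

\subsection{Formation of singularities and critical exponent}\label{sec:crit}

We say that a solution \emph{condenses before time $T$} if the set of $t\in(0,T)$ for which $\mu_t$ has an atom has positive Lebesgue measure. This set is Borel, since the size of the largest atom is upper semicontinuous in $t$. Condensation before time $T$ implies $T_*<T$.

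\begin{theorem}[Condensation below the critical exponent]\label{thm:sub}
\
\begin{enumerate}
\item Let $n=1$. There are universal constants $K_1,T_1$ such that every solution with $\cE(\mu_0)>K_1$ condenses before time $T_1$.
\item Let $1<n<3/2$. There are constants $\delta_n,C_n>0$, depending only on $n$, such that every solution with $\cV(\mu_0)<\delta_n$ condenses before time $C_n\cV(\mu_0)^{n/(n-1)}$.
\end{enumerate}
\end{theorem}

\begin{theorem}[No condensation from the critical exponent on]\label{thm:super}
Let $n\ge3/2$. For every solution, the set $\Sigma:=\{t:\min u_t=0\}$ is compact and Lebesgue negligible. For $t\notin\Sigma$ the function $u_t$ is smooth and $\mu_t^\perp=0$.
\end{theorem}

Thus, for $n\ge1$, \emph{smooth positive data can condense if and only if $n<3/2$.}

\begin{remark}
The inequality $n<3/2$ is equivalent to $\int_0^1H(x^2)\d x<+\infty$. It says that a nondegenerate minimum of $u$ can store only a finite mass in absolutely continuous form. An integral of the same form decides whether the critical mass of \cite{FLST} is finite.
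\end{remark}

\begin{example}[Corners]
Let $n=1$ and let $g\in C^\infty(\T)$ be nonconstant, for instance $g(x)=\sin2\pi x$. For all large $A$, the solution of \eqref{eq:exp} with $h_0=Ag$ develops corners: on a set of times of positive measure, the slope $h_t'$ has an upward jump. Regarded as a function on $\T^d$, this solution shows that the latent singularity is produced by smooth data in every dimension.
\end{example}

\begin{example}[Facets]
Consider \eqref{eq:adl} with the initial slope $s_0(x)=1-\lambda\cos2\pi x$, $0<\lambda<1$. After the normalization \eqref{eq:norm}, $\mu_0$ is the probability measure proportional to $s_0^{-1}\Leb$, and it tends to $\delta_0$ as $\lambda\uparrow1$. For $\lambda$ close to $1$ the slope therefore vanishes in finite time. The density $1/s$ is the derivative of the horizontal position with respect to the height. An atom of $\mu_t$ is thus a flat facet of positive width, on a surface that was initially analytic and strictly monotone.
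\end{example}

\subsection{The exponential model in dimensions up to three}\label{sec:multi}

\begin{theorem}[Blow-up of all large data]\label{thm:multi}
For $d\in\{1,2,3\}$ there are constants $K_d,T_d$ with the following property. If $h_0\in C^\infty(\T^d)$ and $\frac12\int|\nabla h_0|^2\d x>K_d$, then the classical solution of \eqref{eq:exp} has maximal existence time $T_*\le T_d$, and
\[
\lim_{t\uparrow T_*}\ \max_{\T^d}\Delta h_t=+\infty .
\]
\end{theorem}

\begin{remark}[What is not proved]
The set $\Sigma$ of Theorem \ref{thm:super} is empty if $n\ge5/3$. For $3/2\le n<5/3$ we do not decide whether it can be nonempty. For data that depend on two or three variables, Theorem \ref{thm:multi} gives blow-up, but we do not prove that a singular part of $\Delta h$ appears afterwards.
\end{remark}

\section{Dissipation functionals and calculus in $\Mc$}\label{sec:tools}

\subsection{Monotonicity and convexity}

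Let $F$ be a primitive of $r^{1-n}$, with $F(r)=r$ if $n=1$, and set $\cF(\mu):=\int F(u)\d x$. This functional is finite on $\Mc$, since $|F|\le C(1+|H|)$ on bounded sets. Like the entropy in \cite{FLST}, it does not see the singular part.

\begin{lemma}\label{le:mono}
Let $\mu,\tilde\mu\in\Mc$ have the same mass, and let $u,\tilde u\in H^2(\T)$. Then
\begin{gather}
\int(u-\tilde u)''(h-\tilde h)\d x\le0,\label{eq:mono}\\
\cF(\tilde\mu)-\cF(\mu)\ge-\int u''(\tilde h-h)\d x.\label{eq:conv}
\end{gather}
\end{lemma}

\begin{proof}
The integral in \eqref{eq:mono} equals $\int(u-\tilde u)\d(\mu-\tilde\mu)$. By \eqref{eq:Mc}, this is
\[
\int(u-\tilde u)\big(H(u)-H(\tilde u)\big)\d x-\int\tilde u\d\mu^\perp-\int u\d\tilde\mu^\perp\le0.
\]
The function $F\circ H^{-1}$ has the increasing derivative $-H^{-1}$, so it is convex. Therefore
\[
\cF(\tilde\mu)-\cF(\mu)\ge-\int u\big(H(\tilde u)-H(u)\big)\d x=-\int u\d(\tilde\mu-\mu)+\int u\d\tilde\mu^\perp,
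\]
which gives \eqref{eq:conv}.
\end{proof}

By \eqref{eq:ht} and \eqref{eq:conv}, the height of a measure valued solution is an $L^2$ gradient flow of $\cF$, as in \cite{GLLX,GLL19}.

\subsection{Integral inequalities}

\begin{lemma}\label{le:ent}
If $1<n<3/2$ and $u\in C^\infty(\T)$ is positive, then
\begin{equation}\label{eq:ent}
\int u^{2-n}u''''\d x\ge\frac{(2-n)(3-2n)}n\,X(u),\qquad\text{where }X(u):=\int u^{1-n}|u''|^2\d x.
\end{equation}
\end{lemma}

\begin{proof}
Put $Q:=\int u^{-n}|u'|^2u''\d x$ and $Z:=\int u^{-1-n}|u'|^4\d x$. An integration by parts gives $Q=nZ/3$. Since $Q^2\le XZ$, we get $Q\le3X/n$. Hence
\[
\int u^{2-n}u''''\d x=\int(u^{2-n})''u''\d x=(2-n)\big(X-(n-1)Q\big)\ge(2-n)\Big(1-\frac{3(n-1)}n\Big)X.\qedhere
\]
\end{proof}

\begin{lemma}\label{le:LV}
If $u\in H^2(\T^d)$ is nonnegative and $\theta:=\frac{d+2}{d+4}$, then
\begin{equation}\label{eq:LV}
\int_{\{u>0\}}\frac{|\nabla u|^2}u\d x\le3\|\Delta u\|_2,\qquad
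\|\nabla u\|_2\le C_d\,\|u\|_1^{1-\theta}\|\Delta u\|_2^\theta.
\end{equation}
\end{lemma}

\begin{proof}
The first inequality follows from that of \cite{LV}, whose proof we recall. By mollification, addition of a small constant and Fatou's lemma, we may take $u$ smooth and positive. Then
\[
Z:=\int\frac{|\nabla u|^4}{u^2}\d x=\int\frac{|\nabla u|^2\Delta u+2\,D^2u\nabla u\cdot\nabla u}u\d x\le3Z^{1/2}\|\Delta u\|_2,
\]
because $\|D^2u\|_2=\|\Delta u\|_2$. Moreover $\int|\nabla u|^2/u\d x\le Z^{1/2}$.

For the second inequality, split the Fourier series of $\nabla u$ at frequency $R$. This gives $\|\nabla u\|_2^2\le CR^{d+2}\|u\|_1^2+CR^{-2}\|\Delta u\|_2^2$ for every $R>0$, and we optimize in $R$.
\end{proof}

\subsection{Functions with finite dissipation}

\begin{theorem}\label{thm:static}
Let $u\in H^2(\T)$ be nonnegative and smooth on $\{u>0\}$, with $H(u)\in L^1(\T)$ and $\cD(u)+\cI(u)<+\infty$.
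\begin{enumerate}
\item If $n\ge3/2$, then $u>0$ everywhere.
\item If $n<3/2$, define $w:=u''$ on $\{u>0\}$ and $w:=0$ on $\{u=0\}$. Then $w$ is continuous at all but countably many points, and
\begin{gather}
\sup_\T w^2\le3\|u''\|_2^2+3\,\cD(u)^{2/(n+2)}+2\sqrt{\cD(u)\cI(u)},\label{eq:sup}\\
\int H(u)\,w\d x=\cI(u).\label{eq:parts}
\end{gather}
\end{enumerate}
\end{theorem}

\begin{proof}
Let $B$ be a connected component of $\{u>0\}$. We write $\cD_B,\cI_B$ for the integrals in \eqref{eq:func} restricted to $B$, and on $B$ we put
\[
w:=u'',\qquad P:=\tfrac12w^2-u'w',\qquad A^2:=\frac1{|B|}\int_Bw^2\d x.
\]
Since $P'=-u'u''''$, the Cauchy-Schwarz inequality gives
\begin{equation}\label{eq:osc}
\int_B|P'|\d x\le\sqrt{\cD_B\cI_B}.
\end{equation}
Thus $S:=\sup_BP$ is finite. Also $S\ge0$, because $P\ge0$ at a maximum point of $u$ in $B$. Either $B=\T$, or $B=(a,b)$. In the second case $u=u'=0$ at $a$ and $b$, since $u\in C^1(\T)$ is nonnegative.

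\emph{Step 1: $w^2\le2S$ on $B$.} If $B=\T$, it suffices to evaluate $P$ at the extrema of $w$. Let $B=(a,b)$, and suppose that the open set $\{x\in B:w^2>2S\}$ has a component $J$. On $J$ we have $w\ne0$ and $u'w'=\frac12w^2-P>0$, so that
\[
(w^2)'\,\big(|u'|^2\big)'=4w^2u'w'>0 .
\]
Hence $w^2$ and $|u'|^2$ are strictly monotone on $J$, in the same direction. After a reflection we may assume that both increase. The right endpoint of $J$ cannot lie in $B$, since $w^2$ would equal $2S$ there. So it is $b$, and $|u'|^2$ increases strictly to $|u'(b)|^2=0$. This is absurd.

\emph{Step 2: proof of 1.} If $u$ has a zero, there is a component $B=(a,b)$. Step 1 gives $u(x)\le S(x-a)^2$ on $B$. For $n\ge3/2$ this contradicts $u^{1-n}\in L^1(\T)$.

\emph{Step 3: the estimate on one component.} From now on $n<3/2$. We have $P=\frac32w^2-(u'w)'$, and $u'w$ tends to zero at the endpoints of $B$, if there are any. The mean of $P$ over $B$ is therefore $\frac32A^2$. By \eqref{eq:osc} and Step 1,
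\begin{equation}\label{eq:supB}
\sup_Bw^2\le3A^2+2\sqrt{\cD_B\cI_B}.
\end{equation}
If $B=\T$ this proves \eqref{eq:sup}, and the other assertions are obvious.

Let $B=(a,b)$. For small $r>0$, the mean value theorem provides $x_r\in(a+r,a+2r)$ with $|w'(x_r)|\le C/r$, while $u(x_r)\le Cr^2$. Hence $u'w-uw'\to0$ along $x_r$, and the same holds along suitable points tending to $b$. We integrate $(u'w-uw')'=w^2-uu''''$ between these points and use the bound $u\le A|B|^2$ on $B$. This gives
\[
A^2|B|\le\int_Bu|u''''|\d x\le\cD_B^{1/2}\Big(\int_Bu^{2-n}\d x\Big)^{1/2}\le\cD_B^{1/2}\big(A|B|^2\big)^{1-n/2}|B|^{1/2}.
\]
Thus $A^{n+2}\le\cD_B|B|^{3-2n}\le\cD_B$, and \eqref{eq:supB} becomes
\begin{equation}\label{eq:supB2}
\sup_Bw^2\le3\,\cD_B^{2/(n+2)}+2\sqrt{\cD_B\cI_B}.
\end{equation}
This proves \eqref{eq:sup}.

\emph{Step 4: conclusion.} The sum of the numbers $\cD_B$ is finite. By \eqref{eq:supB2}, for each $\eta>0$ only finitely many components satisfy $\sup_B|w|>\eta$. It follows that $w$ is continuous at every zero of $u$ that is not an endpoint of a component. There are countably many endpoints.

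Finally, $0\le u(x)+ru'(x)+\frac12r^2\|w\|_\infty$ for all real $r$, so $|u'|^2\le2\|w\|_\infty u$. Since $n<3/2$, we have $H(r)\sqrt r\to0$ as $r\downarrow0$. Hence $H(u)u'\to0$ at the endpoints of each component, and $\int_BH(u)w\d x=\cI_B$. Summing over $B$ gives \eqref{eq:parts}.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\subsection{Construction of the solution and the case $n\ge3/2$}\label{sec:ex}

\begin{proof}[Proof of Theorem \ref{thm:wp}]
By \eqref{eq:ht} and \eqref{eq:mono}, the function $\|h_t-\tilde h_t\|_2^2$ is nonincreasing for any two solutions. This gives stability and uniqueness. The argument is local in time, so it also shows that a measure valued solution agrees with the classical one on $[0,T_*)$.

\emph{A priori estimates.} Let $0\le\eps\le1$; below, $C$ does not depend on $\eps$ or $t$. Set $\mu^\eps_t:=H_\eps(u^\eps_t)\Leb$, and define its height and its energy as before. Then $\de_t\mu^\eps=\de_x^4u^\eps$, and the mass $\mass_\eps=\int H_\eps(u_0)\d x$ is conserved. Integrations by parts give
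\begin{equation}\label{eq:ids}
\frac{\mathrm d}{\mathrm dt}\frac12\|(u^\eps)''\|_2^2=-\int a_\eps(u^\eps)|(u^\eps)''''|^2\d x,\qquad
\frac{\mathrm d}{\mathrm dt}\cE(\mu^\eps)=-\int\frac{|(u^\eps)'|^2}{a_\eps(u^\eps)}\d x.
\end{equation}
In particular $y_\eps(t):=\|(u^\eps_t)''\|_2$ is nonincreasing. By conservation of mass, $u^\eps_t$ takes the value $\bar u_\eps:=H_\eps^{-1}(\mass_\eps)\le\max u_0$ at some point. Therefore
\begin{equation}\label{eq:linf}
\|u_t^\eps-\bar u_\eps\|_\infty\le y_\eps(t)\le C,\qquad\text{and}\qquad\bar u_\eps\to\bar u\quad\text{as }\eps\downarrow0.
\end{equation}
It follows that $H_\eps(u^\eps)\ge-C$, and that $H(u^\eps_t)$ and $\eps/u^\eps_t$ are bounded in $L^1(\T)$.

Since $a_\eps(u^\eps)\le C$, the first identity in \eqref{eq:ids} gives $\iint|\de_tu^\eps|^2\d x\d t\le C$. Thus $u^\eps$ is bounded in $H^2(\T)$ and is $\frac12$-H\"older in time with values in $L^2(\T)$. By interpolation it is H\"older continuous in $(t,x)$, uniformly in $\eps$. By (P1) and (P2), its maximal existence time can be finite only if $\min u^\eps_t\to0$. For $\eps=0$ this is the second assertion of item 1.

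If $x_0$ is a minimum point of $u_t^\eps$, then
\[
u_t^\eps(x)\le\min u_t^\eps+C|x-x_0|^{3/2}.
\]
For $\eps>0$, the bound on $\eps\int(u_t^\eps)^{-1}\d x$ therefore keeps $\min u_t^\eps$ away from zero, and $u^\eps$ is global. For $\eps=0$ and $n\ge5/3$, the bound on $\int u_t^{1-n}\d x$ does the same.

Let $G(r):=\int_1^rs\,a_\eps(s)^{-1}\d s$. Then $\frac{\mathrm d}{\mathrm dt}\int G(u^\eps)\d x=-y_\eps^2$, and $|G|\le C|H_\eps-H_\eps(1)|$ on the range of $u^\eps$. Hence
\begin{equation}\label{eq:decay}
t\,y_\eps(t)^2\le\int_0^ty_\eps^2\d s\le C.
\end{equation}

\emph{The limit.} Along a sequence $\eps\downarrow0$, the functions $u^\eps$ converge locally uniformly to a continuous $u\ge0$, and $u_t$ is bounded in $H^2(\T)$. The measures $\mu_t^\eps$ have bounded total variation. For every $t$ they converge weakly$^*$ to
\[
\mu_t:=H(u_0)\Leb+\de_x^4\int_0^tu_s\d s,
\]
which is therefore a weakly$^*$ continuous family of measures solving \eqref{eq:weak}. Fatou's lemma gives $H(u_t)\in L^1(\T)$, so $\{u_t=0\}$ is negligible. On $\{u_t>0\}$ we have $H_\eps(u_t^\eps)\to H(u_t)$ locally uniformly, so $\mu_t=H(u_t)\Leb$ there. Since $\mu_t\ge-C\Leb$, the restriction of $\mu_t$ to $\{u_t=0\}$ is nonnegative. Thus $\mu_t\in\Mc$, and we have found a measure valued solution. By uniqueness the whole family $u^\eps$ converges.

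By (P2), the convergence is smooth on compact subsets of $\{t>0,\ u>0\}$. The first bound in \eqref{eq:diss} follows from \eqref{eq:ids} and Fatou's lemma. The second follows from \eqref{eq:linf} and \eqref{eq:decay}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:super}]
By \eqref{eq:diss}, Theorem \ref{thm:static} applies to $u_t$ for almost every $t$, so $\Sigma$ is negligible. It is closed because $u$ is continuous, and bounded by the second estimate in \eqref{eq:diss}. For $t\notin\Sigma$, Theorem \ref{thm:wp} gives smoothness and \eqref{eq:Mc} gives $\mu_t^\perp=0$.
\end{proof}

\subsection{The energy identity in the absence of atoms}

\begin{proposition}\label{prop:EI}
Let $1\le n<3/2$. If a measure valued solution does not condense before time $T$, then \eqref{eq:EI} holds for every $t\in[0,T]$.
\end{proposition}

\begin{proof}
Let $k_\delta$ be even, nonnegative mollifiers with supports shrinking to $0$. For almost every $s$, let $w_s$ be the representative of $u_s''$ given by Theorem \ref{thm:static}. Using \eqref{eq:ht} and $\int w_s\d x=0$, we obtain
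\begin{equation}\label{eq:moll}
\frac12\|k_\delta*h_t'\|_2^2-\frac12\|k_\delta*h_0'\|_2^2=-\int_0^t\Big(\int k_\delta*k_\delta*w_s\d\mu_s\Big)\d s.
\end{equation}
For almost every $s<T$, the measure $\mu_s$ has no atoms, and $w_s$ is bounded and continuous at all but countably many points. For such $s$ we have $k_\delta*k_\delta*w_s\to w_s$ boundedly and $|\mu_s|$-almost everywhere. The singular part is concentrated on $\{u_s=0\}$, where $w_s=0$. By \eqref{eq:parts}, the inner integral in \eqref{eq:moll} therefore tends to
\[
\int w_s\d\mu_s=\int H(u_s)w_s\d x=\cI(u_s).
\]
This inner integral is bounded by $C\|w_s\|_\infty$, which is integrable on $(0,T)$ by \eqref{eq:sup} and \eqref{eq:diss}. We conclude by dominated convergence.
\end{proof}

It remains to show that \eqref{eq:EI} fails for the data of Theorems \ref{thm:sub} and \ref{thm:multi}.

\subsection{Singularities of the exponential model}

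In the next proposition $n=1$, and $h$ is one of the following:
\begin{itemize}
\item the height of a measure valued solution, with $d=1$;
\item a classical solution of \eqref{eq:exp} on $\T^d$ with $d\le3$, in which case $u:=\rme^{-\Delta h}$.
\end{itemize}
We write $E(t):=\frac12\|\nabla h_t\|_2^2$ and $I(t):=\int_{\{u_t>0\}}|\nabla u_t|^2/u_t\d x$.

\begin{proposition}\label{prop:exp}
There are constants $K_d,T_d$ with the following property. If $h$ is defined on $[0,T_d]$ and $E(t)+\int_0^tI\d s=E(0)$ on this interval, then $E(0)\le K_d$.
\end{proposition}

\begin{proof}
Since $d\le3$, there is $\sigma=\sigma(d)$ such that $\max f-\min f\le\sigma\|\Delta f\|_2$ for all $f\in H^2(\T^d)$. We set
\[
T_d:=9\sigma^2,\qquad y(t):=\|\Delta u_t\|_2,\qquad\Phi(t):=\int u_t\d x,\qquad J:=\log\Phi .
\]
Below, $C$ depends only on $d$, and a dot denotes the time derivative.

\emph{Step 1: decay of $\Phi$.} The function $\Phi$ is Lipschitz and
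\begin{equation}\label{eq:Phi}
\dot\Phi=-y^2\qquad\text{almost everywhere.}
\end{equation}
For classical solutions this follows from $\de_tu=-u\Delta^2u$. For measure valued solutions, \eqref{eq:conv} gives $\Phi(t)-\Phi(s)\ge-\int u_s''(h_t-h_s)\d x$ for all $s,t$. This shows that $\Phi$ is Lipschitz. Letting $t\to s$ from both sides and using \eqref{eq:ht}, we get \eqref{eq:Phi}.

The measure $\Delta h_t$ has zero mass and a nonnegative singular part. Hence $\int\log u_t\d x\ge0$, with equality if $u_t>0$ everywhere. It follows that $\Phi\ge1$ and $\min u_t\le1\le\max u_t$, so that
\begin{equation}\label{eq:close}
0\le\Phi-1\le\|u-1\|_\infty\le\sigma y.
\end{equation}
Thus $\dot\Phi\le-(\Phi-1)^2/\sigma^2$, and $\Phi(t)\le1+\sigma^2/t$. In particular $t_1:=\min\{t\ge0:J(t)\le1\}$ satisfies $t_1\le\sigma^2$.

\emph{Step 2: the energy at time $t_1$.} By \eqref{eq:Phi}, $\int_{t_1}^{T_d}y^2\d t\le\rme-1<2$. So there is $t_2\in[t_1,t_1+8\sigma^2]$ with $y(t_2)\le1/(2\sigma)$. By \eqref{eq:close}, $\frac12\le u_{t_2}\le\frac32$. At time $t_2$ there is then no singular part and $|\Delta h_{t_2}|\le\log2$, which gives $E(t_2)\le1$. Lemma \ref{le:LV} yields $I\le3y$, and therefore
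\begin{equation}\label{eq:Et1}
E(t_1)\le1+3\int_{t_1}^{t_2}y\d t\le1+12\sigma.
\end{equation}

\emph{Step 3: the energy lost before $t_1$.} We may assume $t_1>0$, so that $J\ge1$ on $[0,t_1]$. Since $u$ vanishes on the singular part of $\Delta h$, we have $\int\nabla u\cdot\nabla h\d x=\int u\log u\d x$. Jensen's inequality and Lemma \ref{le:LV} give
\[
\Phi J\le\int u\log u\d x\le C\,\Phi^{1-\theta}y^\theta E^{1/2}.
\]
Thus $y$ and $E$ are positive on $[0,t_1]$. With $p:=1/\theta=\frac{d+4}{d+2}\in(1,2)$, the last inequality reads
\[
\frac\Phi y\le C\,E^{p/2}J^{-p}.
\]
Since $-\dot J=y^2/\Phi$, we obtain
\[
-\dot E=I\le3y=3\,\frac\Phi y\,(-\dot J)\le C\,E^{p/2}J^{-p}(-\dot J).
\]
We divide by $E^{p/2}$ and integrate over $(0,t_1)$:
\[
E(0)^{1-p/2}\le E(t_1)^{1-p/2}+C\int_1^{+\infty}r^{-p}\d r.
\]
Together with \eqref{eq:Et1}, this bounds $E(0)$ by a constant that depends only on $d$.
\end{proof}

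\begin{proof}[Proof of Theorem \ref{thm:sub}, item 1]
If the solution does not condense before time $T_1$, Propositions \ref{prop:EI} and \ref{prop:exp} give $\cE(\mu_0)\le K_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:multi}]
The classical solution is $h_t=h_0+\int_0^t\Delta u_s\d s$, where $u$ is given by (P1) with $a(r)=r$ and datum $\rme^{-\Delta h_0}$. It satisfies
\[
\dot E=-\int\Delta h\,\Delta u\d x=\int\log u\,\Delta u\d x=-I.
\]
If $T_*>T_d$, Proposition \ref{prop:exp} gives $E(0)\le K_d$, contrary to the assumption. So $T_*\le T_d$.

On $[0,T_*)$ we have $\frac{\mathrm d}{\mathrm dt}\frac12y^2=-\int|\de_tu|^2/u\d x$. Together with \eqref{eq:close}, this bounds $u_t$ in $H^2(\T^d)$ and $\de_tu$ in $L^2((0,T_*)\times\T^d)$. Since $d\le3$, interpolation shows that $u$ is H\"older continuous up to time $T_*$. If $u_{T_*}$ were positive, (P2) and (P1) would extend the solution. Hence $\min u_t\to0$, that is, $\max\Delta h_t\to+\infty$.
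\end{proof}

\subsection{Singularities for $1<n<3/2$}

\begin{proposition}\label{prop:univ}
Let $1<n<3/2$ and $\kappa:=(n-1)/n$. There is a constant $C$, depending only on $n$, such that every measure valued solution satisfies
\begin{equation}\label{eq:univ}
\|u_t\|_\infty\le Ct^{-1/n},\qquad\int_0^t\cI(u_s)\d s\le Ct^{3\kappa/2}\qquad\text{for }0<t\le1.
\end{equation}
\end{proposition}

\begin{proof}
We prove both bounds for $u^\eps$. They pass to the limit by the convergence obtained in \S\ref{sec:ex} and Fatou's lemma. Take $\eps>0$ so small that $\mass_\eps\le2$ and $\bar u_\eps\le2\bar u$. In this proof $C$ depends only on $n$. The function $Y:=1+y_\eps$ is nonincreasing, and $\|u_t^\eps\|_\infty\le CY(t)$ by \eqref{eq:linf}.

Consider the entropy density
\[
G_\eps(r):=\frac{r^{3-2n}}{3-2n}-\eps H(r),\qquad\text{for which}\quad G_\eps'(r)\,a_\eps(r)=r^{2-n}.
\]
Then $\frac{\mathrm d}{\mathrm dt}\int G_\eps(u^\eps)\d x=-\int(u^\eps)^{2-n}(u^\eps)''''\d x$, and $-2\le\int G_\eps(u_t^\eps)\d x\le CY(t)^{3-2n}$. Lemma \ref{le:ent} gives
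\begin{equation}\label{eq:X}
\int_s^{+\infty}X(u_r^\eps)\d r\le CY(s)^{3-2n}\qquad\text{for every }s\ge0.
\end{equation}
For $r\in[t/2,t]$ we have $y_\eps(t)^2\le y_\eps(r)^2\le CY(t/2)^{n-1}X(u_r^\eps)$. We integrate in $r$ and use \eqref{eq:X} and $Y\ge1$ to find
\[
t\,Y(t)^2\le C\,Y(t/2)^{2-n}\qquad\text{for }0<t\le1.
\]
Multiply by $t^{(2-n)/n}$. The finite number $M:=\sup_{0<t\le1}t^{1/n}Y(t)$ then satisfies $M^2\le CM^{2-n}$. Hence $M\le C$, which proves the first bound.

Since $H\ge0$ and $\int H(u^\eps)\d x\le2$, the Cauchy-Schwarz inequality gives
\[
\cI(u^\eps)=\int H(u^\eps)(u^\eps)''\d x\le C\,X(u^\eps)^{1/2}.
\]
For $0<s\le1$, it follows from \eqref{eq:X} that
\[
\int_s^{2s}\cI(u_r^\eps)\d r\le Cs^{1/2}Y(s)^{(3-2n)/2}\le Cs^{\frac12-\frac{3-2n}{2n}}=Cs^{3\kappa/2}.
\]
Summing over $s=2^{-j}t$, $j\ge1$, proves the second bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sub}, item 2]
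The solution of $-\Gamma''=\delta_0-\Leb$ with zero mean is $\Gamma(x)=\frac1{12}-\frac12x(1-x)$, $0\le x\le1$. For a probability measure $\mu$ we therefore have
\begin{equation}\label{eq:EV}
\cE(\mu)=\frac12\iint\Gamma(x-y)\d\mu(x)\d\mu(y)=\frac1{24}-\frac14\cV(\mu).
\end{equation}
Let $0<t\le1$. We have $\mu_t\ge H(\|u_t\|_\infty)\Leb$, and we use this inequality for one of the two factors in \eqref{eq:V}. With the first bound in \eqref{eq:univ}, this gives
\begin{equation}\label{eq:lower}
\cV(\mu_t)\ge\tfrac16H(\|u_t\|_\infty)\ge c\,t^\kappa,\qquad c=c(n)>0.
\end{equation}
Suppose that the solution does not condense before time $t$. Proposition \ref{prop:EI}, the identity \eqref{eq:EV} and the second bound in \eqref{eq:univ} give
\begin{equation}\label{eq:upper}
\cV(\mu_t)=\cV(\mu_0)+4\int_0^t\cI(u_s)\d s\le\cV(\mu_0)+4Ct^{3\kappa/2}.
\end{equation}
Note that $\cV(\mu_0)>0$, since $\mu_0$ has a density. We choose $t$ by $t^\kappa=2\cV(\mu_0)/c$; then $t\le1$ if $\delta_n\le c/2$. Now \eqref{eq:lower} and \eqref{eq:upper} yield
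\[
\cV(\mu_0)\le4C\,(2/c)^{3/2}\,\cV(\mu_0)^{3/2}.
\]
This is false when $\cV(\mu_0)<\delta_n$ and $\delta_n$ is small enough. Hence the solution condenses before the time $t=\big(2\cV(\mu_0)/c\big)^{n/(n-1)}$.
\end{proof}

\end{document}
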